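\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cQ}{\mathcal{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}[1]{\langle #1\rangle}
\let\pt=\partial
\let\om=\omega

\begin{document}

\title{Stable Solutions of the Coulomb Lenard-Balescu Equation\\ Do Not Concentrate}
\author{Claude}
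\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lenard-Balescu equation describes collisions in a Penrose stable plasma, with dynamical
screening taken into account. We study the spatially homogeneous equation with the Coulomb
potential in three dimensions, for data with power-law tails, of any size and with no symmetry.
We prove that a unique smooth solution exists for as long as it remains uniformly Penrose stable
and keeps its rate of decay at infinite velocity. No upper bound on the solution or on its
dielectric function is assumed at bounded velocities. In particular, a stable solution cannot
blow up by concentration in a bounded region. For the Landau equation such singularities were
excluded by Guillen and Silvestre through the Fisher information; here they are excluded by
screening. We also justify the Landau approximation for large data, on every time interval on
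which the Landau solution is stable.
\end{abstract}

\tableofcontents

\section{Introduction}

The force between two charges in a plasma is modified by the response of all the other charges.
The kinetic equation that includes this effect is due to Balescu \cite{Balescu} and Lenard
\cite{Lenard}. For a spatially homogeneous density $F(t,v)\ge0$, $v\in\R^3$, it reads
\begin{equation}\label{LB}
\pt_tF=\cQ(F):=\nabla\cdot\int_{\R^3}B(v,v-v_*;\nabla F)\,(F_*\nabla F-F\nabla_*F_*)\dd v_*,
\qquad F|_{t=0}=F_0 .
\end{equation}
For the Coulomb potential, the kernel and the dielectric function are
\begin{equation}\label{kernel}
B(v,w;\nabla F)=\int_{|k|\le K}\frac{k\otimes k}{|k|^4}\,
\frac{\delta(k\cdot w)}{|\varepsilon(k,k\cdot v)|^2}\dd k,\qquad
\varepsilon(k,k\cdot v)=1+\frac1{|k|^2}\,\chi\Big(\frac k{|k|},\frac{k\cdot v}{|k|}\Big),
\end{equation}
where, for a direction $\om\in\Sp^2$ and a phase velocity $u\in\R$,
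\begin{equation}\label{chi}
\chi(\om,u)=\int_\R\frac{\pt_u\phi(\om,u')}{u-u'-i0}\dd u',\qquad
\phi(\om,u)=\int_{\om\cdot v=u}F .
\end{equation}
The cutoff $K<\infty$ removes close encounters and is part of the model. There is no cutoff at
small $k$. The equation is meant for densities that are linearly stable for the Vlasov-Poisson
dynamics. By the criterion of Penrose \cite{Penrose}, this is the case when $\chi$ avoids the
half line $(-\infty,0]$.

The linearization of \eqref{LB} at a Maxwellian was studied by Merchant and Liboff \cite{ML} and
by Strain \cite{Strain}, who showed that the kernel is unbounded, because $\varepsilon$ nearly
vanishes at large phase velocities. The nonlinear results in the literature concern smooth short
range potentials. For those, Duerinckx and Winter \cite{DW} constructed global solutions near
Maxwellians and local solutions for stable data, and Jung and Nguyen \cite{JN} extended the
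theory near Maxwellians to a periodic box. Both the Coulomb case and the continuation of large
solutions are left open in \cite{DW}. A recent numerical method is given in \cite{CGMT}.

In physics, \eqref{LB} is used until the time at which $F$ ceases to be stable; see for instance
\cite{CDR}. This presupposes that the equation develops no singularity of its own before that
time. For the Landau equation, which corresponds to $\varepsilon\equiv1$, the same question was
open for decades, since mass, energy and entropy do not control the concentration caused by
friction. Regularity was known under an assumed bound in $L^p$, $p>3/2$, or similar conditions
\cite{Silvestre,ABDL}, until Guillen and Silvestre \cite{GS} proved that the Fisher information
decreases. Their proof uses the invariances of the Landau kernel, which the factor
$|\varepsilon|^{-2}$ destroys. The purpose of this paper is to exclude concentration for
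\eqref{LB} by a different mechanism.

\subsection{Main Results}

Fix $n>5$. Let $S^{-n}$ be the Fr\'echet space of smooth functions such that
$|\pt^\alpha F|\lesssim_\alpha\inn v^{-n-|\alpha|}$ for all $\alpha$. We measure stability by the
\emph{Penrose margin}
\begin{equation}\label{margin}
\kappa(F):=\inf_{s\ge0,\ \om\in\Sp^2,\ u\in\R}\ \inn u^{n-3}\,
\frac{|s+\chi(\om,u)|}{\min\{s,1\}+\inn u^{-2}} .
\end{equation}
Here $s$ stands for $|k|^2$, so that the numerator is $|k|^2|\varepsilon|$. We call $F$
\emph{admissible} if $F\in S^{-n}$, $F\ge0$ and $\kappa(F)>0$. The weights in \eqref{margin}
record the size of $\chi$ at infinity. Indeed, by the proof of Proposition \ref{prop-smooth}(ii),
a nonnegative $F\in S^{-n}$ is admissible if and only if $\chi$ avoids $(-\infty,0]$ and
$|\pt_u\phi|\gtrsim|u|^{1-n}$ for large $|u|$. The anisotropic kappa distributions
$c\,(1+v\cdot Qv)^{-n/2}$, with any $c>0$ and any matrix $Q>0$, are examples.

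\begin{theorem}[Local well-posedness]\label{theo-1}
Let $K>0$ and let $F_0$ be admissible. Then \eqref{LB} has a unique maximal solution
$F\in C^1([0,T_*);S^{-n})$, $0<T_*\le\infty$, that is admissible at each time. It conserves mass,
momentum and energy.
\end{theorem}

The next theorem is the main result. It characterizes the lifespan.

\begin{theorem}[No concentration]\label{theo-2}
Let $F$ be the solution of Theorem \ref{theo-1}, and let $T\le T_*$ be finite. Suppose that, for
some $M\ge1$ and all $t<T$,
\begin{equation}\label{hyp}
\kappa(F(t))\ge\frac1M,\qquad F(t,v)\le M|v|^{-n}\quad\text{for }|v|\ge M .
\end{equation}
Then $T<T_*$, and for every $\alpha$,
\[
\sup_{t\le T,\ v\in\R^3}\inn v^{n+|\alpha|}|\pt^\alpha F(t,v)|\le C(\alpha,F_0,K,M,T).
\]
Conversely, \eqref{hyp} holds for some $M$ whenever $T<T_*$.
\end{theorem}

Thus, if $T_*<\infty$, either the Penrose margin closes, or $|v|^nF$ becomes unbounded outside
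\emph{every} ball. The conditions \eqref{hyp} do not by themselves bound any $L^p$ norm with
$p>1$. For example, for $1<a<3$ they hold uniformly in $\delta\in(0,1)$ for the functions
$(\delta^2+|v|^2)^{-a/2}\inn v^{a-n}$, which are unbounded in $L^{3/a}$. The first step of the
proof also applies in a periodic box, where it bounds the density in every $L^p$, $p<\infty$; see
Remark \ref{rem-box}.

Our last result concerns the limit of a large Coulomb logarithm $\log K$, in which \eqref{LB}
formally reduces to the Landau equation \cite{Lenard,AV},
\begin{equation}\label{Landau}
\pt_tf=\nabla\cdot\int_{\R^3}\frac{\pi}{|v-v_*|}
\Big(\mathbb I-\frac{(v-v_*)\otimes(v-v_*)}{|v-v_*|^2}\Big)(f_*\nabla f-f\nabla_*f_*)\dd v_* .
\end{equation}
A limit of this kind was proved in \cite{DW} for smooth potentials of shrinking range.

\begin{theorem}[Landau approximation]\label{theo-3}
Let $f\in C([0,T];S^{-n})$ solve \eqref{Landau}, with $f(0)$ admissible. Let $F^K$ be the
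solution of \eqref{LB} with cutoff $K$ and datum $f(0)$.
\begin{enumerate}
\item If $f(t)$ is admissible for all $t\in[0,T]$, then for large $K$ the solution $F^K$ exists
on $[0,T/\log K]$, and
\[
\sup_{t\le T,\ v\in\R^3}\inn v^n\,\big|F^K(t/\log K,v)-f(t,v)\big|\le\frac C{\log K}.
\]
\item If $f(t)$ has a growing mode at some time $t$, that is, if
$\int f(t,v)(z-\om\cdot v)^{-2}\dd v\in(0,\infty)$ for some $\om$ and some $z$ with $\im z<0$,
then there is no sequence $K\to\infty$ along which $F^K(t/\log K)$ is defined and converges weakly
to $f(t)$.
\end{enumerate}
\end{theorem}

Theorem \ref{theo-2} is a continuation criterion: we do not decide here for which data
\eqref{hyp} holds for all times, and we have not been able to deduce its second condition from
the first. Its constants depend on $K$, so it does not reprove \cite{GS}. Data with Gaussian tails
are not covered. We now describe the main points of the proof.

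\subsubsection*{Screening Bounds the Friction}

We write \eqref{LB} as $\pt_tF=\dv(A\nabla F-bF)$, where $A$ and $b$ are averages over the planes
through $v$. The friction exerted by a plane is proportional to $\im\chi$, while the screening
factor is at most $C(\im\chi)^{-2}$. As a result, $b\cdot A^{-1}b$ is bounded by an average of
$1/\phi$, however concentrated $F$ is. The Penrose condition in turn bounds $\phi$ from below,
because $\re\chi$ obeys a maximum principle. The $L^p$ estimates therefore become linear.

\subsubsection*{Screening Degenerates the Diffusion}

Where $\chi$ is large, the diffusion is switched off as well, so the equation is not uniformly
parabolic. We show that $A\gtrsim\Lambda^{-2}$, where $\Lambda(v)$ is one plus the average of
$|\chi|$ over the planes through $v$. By the smoothing property of the Radon transform, $\Lambda$
has one more derivative than $F$. An $L^2$ bound on $F$ then puts $\Lambda$ in $L^6$, which is
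enough for a Moser iteration, as for the non-uniformly elliptic equations of \cite{Trudinger}.

\subsubsection*{From Boundedness to Smoothness}

The coefficients depend on $\nabla F$, and a bound on $F$ gives them no modulus of continuity. We
use that the tensor $\pt_kA_{ij}$ is fully symmetric. This removes the worst term from the $H^1$
estimate, much as in the theory of degenerate equations \cite{OR}. A weighted interpolation
inequality then shows that the degenerate dissipation dominates what remains. At large velocities
the diffusion is produced by plasma waves. For power-law tails it is scale invariant, and the
same estimate applies on each dyadic annulus.

\subsection{Notations}

We write $\inn v=(1+|v|^2)^{1/2}$, $L=K^2$ and $\Sigma=\Sp^2\times\R$. For functions on $\Sigma$,
a prime denotes $\pt_u$. The letter $Z$ denotes any of the rotation fields $v_i\pt_j-v_j\pt_i$, or
the corresponding field on $\Sp^2$, and $Z^j$ any product of $j$ of them. For $z\in\mathbb C$ we
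set $d(z)=\operatorname{dist}(z,(-\infty,0])$; note that $|\im z|\le d(z)$. Implicit constants
may depend on $n$, on the bounds assumed in each statement, and, except in Section
\ref{sec-pf3}, on $K$.

\subsection{Organization of the Paper}

Section \ref{sec-pre} rewrites the equation with the Radon transform and draws two consequences
of stability. Section \ref{sec-op} estimates the coefficients, and Section \ref{sec-energy}
contains the energy estimates. The three theorems are proved in Sections \ref{sec-pf1},
\ref{sec-pf2} and \ref{sec-pf3}.

\section{Preliminaries}\label{sec-pre}

\subsection{Operators}

Define the Radon transform, its adjoint, and the Cauchy operator in $u$ by
\[
\cR f(\om,u)=\int_{\om\cdot v=u}f,\qquad \cR^*g(v)=\int_{\Sp^2}g(\om,\om\cdot v)\dd\om,\qquad
\cH\psi(u)=\int_\R\frac{\psi(u')}{u-u'-i0}\dd u' .
\]
Radon transforms were used to study the collision kernel in \cite{DW}. We have $\phi=\cR F$ and
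$\chi=\chi[F]=\cH\phi'$, so that
\begin{equation}\label{reim}
\im\chi=\pi\phi',\qquad
\re\chi(\om,u)=\mathrm{p.v.}\!\int_\R\frac{\phi(\om,u)-\phi(\om,u')}{(u-u')^2}\dd u' .
\end{equation}
Expanding $(u^3-u'^3)/(u-u')$ gives
\begin{equation}\label{expand}
u^2\chi=-\rho+\frac1u\Big(\cH(u^3\phi')-2\,\om\cdot\!\int vF\dd v\Big),\qquad \rho=\int F\dd v .
\end{equation}
In polar coordinates $k=\sqrt s\,\om$, equation \eqref{LB} becomes
\begin{equation}\label{FP}
\pt_tF=\dv(A\nabla F-bF),\qquad A=\cR^*(\om\otimes\om\,g),\qquad b=\cR^*(\om\,h),
\end{equation}
where
\begin{equation}\label{gh}
g=J(\chi)\,\phi,\qquad h=J(\chi)\,\phi',\qquad J(z)=\frac12\int_0^L\frac{s\dd s}{|s+z|^2}.
\end{equation}
The Landau equation \eqref{Landau} is the case $J\equiv1$. In both cases,
\begin{equation}\label{sym}
\pt_kA_{ij}=\cR^*(\om_i\om_j\om_k\,g')\quad\text{is symmetric in }i,j,k .
\end{equation}

\begin{lemma}\label{lem-J}
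Let $z=x+iy\notin(-\infty,0]$.
\begin{enumerate}
\item[(i)] $J\gtrsim\inn z^{-2}$, $\ y^2J\le L^2/4$, and $|\nabla J|\le2J/d(z)$.
\item[(ii)] If $|z|\le L/2$, then $|\pt_xJ|\lesssim1/d(z)$.
\item[(iii)] If $|z|\le L/2$ and $x<0$, then
\begin{equation}\label{Jformula}
2|y|J=|y|\log\frac{|L+z|}{|z|}
+|x|\Big(\pi-\arctan\frac{|y|}{L+x}-\arctan\frac{|y|}{|x|}\Big).
\end{equation}
If in addition $|y|\le|x|$, then $J\ge\pi|x|/(4|y|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $|y|\le d(z)\le|s+z|\le L+|z|$. Since $\pt_x$ acts on $|s+z|^{-2}$ as
$\pt_s$, an integration by parts gives $2\pt_xJ=L|L+z|^{-2}-\int_0^L|s+z|^{-2}\dd s$, and (ii)
follows. Formula \eqref{Jformula}, which appears in \cite{Strain}, is an elementary integration.
The logarithm in it is nonnegative, and each arctangent is at most $\pi/4$ when $|y|\le|x|$.
\end{proof}

\subsection{Energy Norms}

For $m\in\R$ and an integer $k\ge0$, set
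\[
\|f\|_{X^k_m}^2=\sum_{j\le k}\int_{\R^3}\inn v^{2(m+j)-3}|\nabla^jf|^2\dd v,\qquad
\|g\|_{Y^k_m}^2=\sum_{i+j\le k}\int_\Sigma\inn u^{2(m+i)-1}|\pt_u^iZ^jg|^2\dd\om\dd u .
\]
The index $m$ is a rate of decay. The $X^k_m$ norm is equivalent to the $\ell^2$ sum, over dyadic
$N\ge1$, of the $H^k$ norms of $N^mf(N\cdot)$ on a fixed annulus (a ball if $N=1$). The same
holds for $Y^k_m$, with only $u$ rescaled. In particular, $Y^0_{1/2}=L^2(\Sigma)$, and for
$k\ge2$,
\begin{equation}\label{algebra}
|f|\lesssim\inn v^{-m}\|f\|_{X^2_m},\qquad |g|\lesssim\inn u^{-m}\|g\|_{Y^2_m},\qquad
X^k_m\cdot X^k_{m'}\subset X^k_{m+m'} .
\end{equation}
Also $S^{-n}\cdot X^k_m\subset X^k_{m+n}$, and $\bigcap_kX^k_n\subset S^{-n}\subset X^k_m$ for
$m<n$. The operator $\cH$ is bounded on $Y^k_{1/2}$, because it is bounded on $L^2$ and commutes
with $\pt_u$, $u\pt_u$ and $Z$.

\begin{lemma}\label{lem-Radon}
For $k\ge0$ and $m\ge5/2$,
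\[
\|\cR f\|_{Y^k_{m-2}}+\|\pt_u\cR f\|_{Y^k_{m-1}}\lesssim\|f\|_{X^k_m},\qquad
\|\cR^*g\|_{X^{k+1}_{1/2}}\lesssim\|g\|_{Y^k_{1/2}} .
\]
\end{lemma}

\begin{proof}
The Fourier transform of $\cR f(\om,\cdot)$ is $r\mapsto\widehat f(r\om)$. By Plancherel's
theorem, Hardy's inequality and duality,
\begin{equation}\label{Planch}
\|\pt_u\cR f\|_{L^2}=c\|f\|_{L^2},\quad \|\cR f\|_{L^2}\lesssim\||v|f\|_{L^2},\quad
\|\nabla\cR^*g\|_{L^2}+\||v|^{-1}\cR^*g\|_{L^2}\lesssim\|g\|_{L^2}.
\end{equation}
We have $\pt_u\cR f=\om\cdot\cR(\nabla f)$, $u\cR f=\om\cdot\cR(vf)$ and $Z\cR f=\cR Zf$. Hence
$u^p\pt_u^iZ^j\cR f$ is a combination, with bounded coefficients depending only on $\om$, of terms
$\cR(v^\beta\pt^\alpha Z^jf)$ with $|\beta|=p$ and $|\alpha|=i$. Applying the first two estimates
in \eqref{Planch} to these terms proves the first claim when $m-3/2$ is a positive integer. The
general case follows by interpolation.

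For the second claim, note that $\pt_i\cR^*g=\cR^*(\om_ig')$, $v\cdot\nabla\cR^*g=\cR^*(ug')$ and
$Z\cR^*g=\cR^*Zg$. The fields $\pt_i$, $v\cdot\nabla$, $Z$ generate $\inn v\nabla$ over symbols of
order zero, and their commutators with $\nabla$ are constant fields. We apply at most $k$ of them
to $\cR^*g$ and use the last estimate in \eqref{Planch}.
\end{proof}

\subsection{Consequences of Stability}

The next lemma uses no upper bound on $F$.

\begin{lemma}\label{lem-stab}
Let $F\in S^{-n}+X^2_n$ satisfy $\kappa(F)\ge\kappa_0>0$. With constants depending only on
$\kappa_0$, $n$ and $K$,
\[
d(\chi)\gtrsim\inn u^{1-n},\qquad \phi\gtrsim\inn u^{2-n},\qquad J(\chi)\lesssim\inn u^{n-3}.
\]
\end{lemma}

\begin{proof}
The bound $d(\chi)\ge\kappa_0\inn u^{1-n}$ is immediate from \eqref{margin}. Let
$p(u)=\inn u^{2-n}$. By \eqref{expand}, $\re\cH p'$ is negative for large $|u|$, so that
$\re\cH p'\le C\inn u^{1-n}$ on $\R$. Fix $\om$ and $\tau>0$, and suppose that $\phi-\tau p$ takes
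a negative value. Since it vanishes at infinity, it has a global minimum. At that point
$\phi'=\tau p'$, and \eqref{reim} gives $\re\cH(\phi-\tau p)'\le0$. Therefore
\[
|\im\chi|\le C\tau\inn u^{1-n},\qquad \re\chi\le C\tau\inn u^{1-n},
\]
and $d(\chi)\le2C\tau\inn u^{1-n}$. This is impossible if $\tau<\kappa_0/(2C)$, which proves the
lower bound on $\phi$.

Let $\sigma=\inn u^{3-n}$ and $x=\re\chi$. For $s\in[0,L]$ we have
$|s+\chi|\gtrsim|s+x|+\sigma(s+\inn u^{-2})$. If $x<0$, the range $|x|/2\le s\le2|x|$ contributes
to $J$ at most $C|x|\int_\R((s+x)^2+\sigma^2x^2)^{-1}\dd s\lesssim1/\sigma$. For all other $s$ we
have $|s+\chi|\gtrsim s+\inn u^{1-n}$, and these contribute at most
$C(1+\log\inn u)\lesssim1/\sigma$.
\end{proof}

\section{Nonlinear Collision Operator}\label{sec-op}

\subsection{Coefficients of a Regular Density}

\begin{proposition}\label{prop-smooth}
Let $k\ge2$. Let $F=G+f$, where $G$ lies in a bounded subset of $S^{-n}$, $f$ lies in a bounded
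subset of $X^k_n$, and $\kappa(F)\ge\kappa_0>0$.
\begin{enumerate}
\item[(i)] We have $A\gtrsim\inn v^{-1}\mathbb I$. The map $f\mapsto(g,h)$ is bounded and
Lipschitz from $X^k_n$ to $Y^k_{1/2}$, and so is $f\mapsto(A,b)$ from $X^k_n$ to $X^{k+1}_{1/2}$.
\item[(ii)] There are uniform constants $\eta,\kappa_1>0$ such that
$\kappa(F+\tilde f)\ge\kappa_1$ whenever $\|\tilde f\|_{X^2_n}\le\eta$. The same holds if
$\tilde f$ is small in $S^{-n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal U^k$ be the space of functions on $\Sigma$ whose $H^k$ norms on the rescaled dyadic
pieces are bounded. It is a Banach algebra, composition with a function having bounded
derivatives of all orders is Lipschitz on its bounded sets, and
\[
Y^k_0\subset\mathcal U^k\subset L^\infty,\qquad \inn u^{-1}\mathcal U^k\subset Y^k_{1/2}.
\]
The functions $\inn u^{n-2}\phi$ and $\inn u^{n-1}\phi'$ are bounded in $\mathcal U^k$. This
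follows by differentiation under the integral sign for $G$, and from Lemma \ref{lem-Radon} for
$f$. Since $n>5$, the functions $\phi'$ and $u^3\phi'$ are bounded in $Y^k_{1/2}$, and hence so are
their images under $\cH$. By Lemma \ref{lem-stab}, $\rho\gtrsim1$. By \eqref{expand}, there is
then a uniform $U$ such that, for $|u|\ge U$,
\[
\xi_1=-u^2\re\chi,\qquad \xi_2=|u|^{n-1}|\im\chi|,\qquad \xi_3=|u|^{n-2}\phi
\]
are bounded in $\mathcal U^k$, are bounded below, and satisfy $|\im\chi|\le|\re\chi|$ and
$|\chi|\le L/2$. For the lower bound on $\xi_2$ we used that $d(\chi)=|\im\chi|$ when
$\re\chi<0$.

By \eqref{Jformula}, in this region $u^2|\im\chi|J(\chi)=\Psi(\xi_1,\xi_2,\log|u|)$, where $\Psi$
is bounded below and has bounded derivatives of all orders. Thus
\[
g=\frac{\Psi\,\xi_3}{|u|\,\xi_2},\qquad h=\pm\frac{\Psi}{\pi u^2},
\]
with a locally constant sign. For $|u|\le2U$, $\chi$ takes values in a compact set on which $J$ is
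smooth and positive. This shows that $g\gtrsim\inn u^{-1}$, whence $A\gtrsim\inn v^{-1}\mathbb I$,
and that $\inn ug$ and $\inn uh$ are bounded in $\mathcal U^k$. The same formulas give the
Lipschitz bound for nearby $f$, and for distant $f$ it follows from boundedness. Lemma
\ref{lem-Radon} completes the proof of (i).

A perturbation of size $\eta$ as in (ii) changes $\chi$ by $O(\eta\inn u^{-2})$ and $\im\chi$ by
$O(\eta\inn u^{1-n})$. For small $\eta$ it therefore preserves the properties $d(\chi)\gtrsim1$
for $|u|\le U$, and $\xi_1\approx1$, $\xi_2\gtrsim1$ for $|u|\ge U$. These properties bound
$\kappa$ from below: for $|u|\ge U$, use $|s+\chi|\ge|\im\chi|$ if $s\le2|\re\chi|$, and
$|s+\chi|\ge s/2$ otherwise.
\end{proof}

\subsection{Coefficients of a Rough Density}

We now give up the upper bound on $\chi$. The following observation replaces uniform ellipticity.

\begin{lemma}\label{lem-ell}
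Let $g\ge0$. Suppose that $g(\om,\om\cdot v)\ge\nu\inn{\psi(\om)}^{-2}$ for all $\om$ in a set
$\Omega\subset\Sp^2$ with $|\Omega|\ge1$. Then
$A(v)\gtrsim\nu\,(1+\|\psi\|_{L^1(\Sp^2)})^{-2}\,\mathbb I$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality, $|\psi|\le2\|\psi\|_{L^1}$ on a subset $\Omega'\subset\Omega$ of measure
at least $1/2$. For every unit vector $e$, $\int_{\Omega'}(\om\cdot e)^2\dd\om\gtrsim1$.
\end{proof}

Let $F$ be admissible, with
\begin{equation}\label{rough}
\kappa(F)\ge1/M,\qquad F\le M_1\inn v^{-n}.
\end{equation}
By Lemma \ref{lem-stab}, $\phi\approx\inn u^{2-n}$ and $\rho\approx1$. Let $N_0$ be a large dyadic
number, depending on $M$, $M_1$ and $K$. The index $N$ will range over $1$ and the dyadic numbers
$N\ge N_0$. Fix a smooth $\vartheta:\R^3\to[0,1]$ that vanishes for $|x|\le1/16$ and equals one for
$|x|\ge1/8$. Set
\[
F_1=F,\quad \cO_1=\{|x|<2N_0\};\qquad
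F_N(x)=N^n\vartheta(x)F(Nx),\quad \cO_N=\{\tfrac12<|x|<4\}\quad(N\ge N_0).
\]
Let $\zeta_N\in C_c^\infty(\cO_N;[0,1])$ equal one on $\{|x|\le N_0\}$ if $N=1$, and be a fixed
function equal to one on $\{1\le|x|\le2\}$ otherwise. Define
\begin{equation}\label{defY}
y_N[F]=\int\zeta_N^4|\nabla F_N|^2\dd x,\qquad \cY[F]=1+\sup_Ny_N[F]<\infty .
\end{equation}

\begin{proposition}\label{prop-rough}
Assume \eqref{rough} and write $\cY=\cY[F]$. Then
\begin{equation}\label{upper}
\|A\|_{X^2_{1/2}}+\|b\|_{X^2_{1/2}}\lesssim\cY^{1/2},\qquad \|b\|_{X^1_{1/2}}\lesssim1 .
\end{equation}
For each $N$ there is a function $\Lambda_N\ge1$ on $\cO_N$ such that
\begin{equation}\label{lower}
A(Nx)\gtrsim N^{-1}\Lambda_N(x)^{-2}\,\mathbb I,\qquad \|\Lambda_N\|_{H^1(\cO_N)}\lesssim1,\qquad
\|\Lambda_N\|_{H^2(\cO_N)}\lesssim\cY^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Splitting of $\chi$.} Summing over dyadic annuli gives $\|F_N\|_{X^0_3}\lesssim1$
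and $\|F_N\|_{X^1_3}\lesssim\cY^{1/2}$. Let $\phi_N=\cR F_N$ and $\chi_N=\chi[F_N]$. By Lemma
\ref{lem-Radon},
\begin{equation}\label{chiN}
\|\chi_N\|_{L^2(\Sigma)}\lesssim1,\qquad
\|\chi_N\|_{Y^1_{1/2}}+\|\phi_N\|_{Y^1_{1/2}}\lesssim\cY^{1/2}.
\end{equation}
For $N\ge N_0$ and $1/4\le|u|\le4$ we have
\begin{equation}\label{split}
\phi(\om,Nu)=N^{2-n}\phi_N(\om,u),\qquad \chi(\om,Nu)=N^{1-n}\chi_N(\om,u)-N^{-2}e_N(\om,u),
\end{equation}
where
\[
e_N(\om,u)=\int\frac{(1-\vartheta(v/N))F(v)}{(u-\om\cdot v/N)^2}\dd v .
\]
The function $e_N$ is real and has bounded derivatives. If $N_0$ is large, then $e_N\approx1$ and
$N^{-2}e_N\le L/4$. Below, $\chi$, $g$ and $h$ are evaluated at $(\om,Nu)$, and $\chi_N$ at
$(\om,u)$.

\emph{Step 2: Proof of \eqref{lower}.} We claim that, for $N\ge N_0$ and $1/4\le|u|\le4$,
\begin{equation}\label{glow}
g\gtrsim N^{-1}\inn{\chi_N}^{-2}.
\end{equation}
If $|\chi_N|\le cN^{n-3}$ with $c$ small, then $-\re\chi\approx N^{-2}$, $|\im\chi|\le|\re\chi|$
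and $|\chi|\le L/2$. Lemma \ref{lem-J}(iii) gives $J\gtrsim N^{n-3}/|\chi_N|$. Otherwise
$\inn\chi\lesssim N^{3-n}|\chi_N|$, and Lemma \ref{lem-J}(i) gives
$J\gtrsim N^{n-3}|\chi_N|^{-2}$. Since $\phi\gtrsim N^{2-n}$, \eqref{glow} follows in both cases.
For $N=1$ it holds for all $|u|\le2N_0$, by Lemma \ref{lem-J}(i).

Set $\Lambda_N=1+\cR^*|\chi_N|$. For $N\ge N_0$ and $x\in\cO_N$, the set of $\om$ with
$|\om\cdot x|\ge1/4$ has measure at least $2\pi$. Lemma \ref{lem-ell} therefore gives the first
bound in \eqref{lower}, for every $N$. Taking the modulus does not increase the $Y^1_{1/2}$ norm,
so the other two bounds follow from \eqref{chiN} and Lemma \ref{lem-Radon}.

\emph{Step 3: Proof of \eqref{upper}.} Let $N\ge N_0$ and $1\le|u|\le2$, and write $\chi=x+iy$. By
Lemmas \ref{lem-stab} and \ref{lem-J}(i), at the point $\chi$,
\[
J+|y||\nabla J|\lesssim N^{n-3},\qquad |\nabla J|\lesssim N^{2n-4}.
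\]
We need better bounds on $\pt_xJ$, because it multiplies the derivatives of $N^{-2}e_N$. They are
\[
|\pt_xJ|\lesssim N^{n-1}\inn{\chi_N},\qquad |y||\pt_xJ|\lesssim\inn{\chi_N}.
\]
If $|\chi|\le L/2$, these follow from Lemma \ref{lem-J}(ii). If $|\chi|>L/2$, then
$|\chi_N|\gtrsim N^{n-1}$, and they follow from the previous display. Let $D$ denote $Z$ or the
derivative in the rescaled variable $u$. Differentiating $g=J\phi$ and $\pi h=yJ$, and using
\eqref{split}, we get
\[
|g|+|Dg|\lesssim N^{-1}\big(\inn{\chi_N}+|D\chi_N|+|D\phi_N|\big),\qquad
|h|\lesssim N^{-2}|\chi_N|,\qquad |Dh|\lesssim N^{-2}\big(\inn{\chi_N}+|D\chi_N|\big).
\]
The same bounds hold for $N=1$ and $|u|\le N_0$, where $J$, $\nabla J$ and $y\nabla J$ are
bounded. By \eqref{chiN},
\[
\|g\|_{Y^1_{1/2}}^2+\|h\|_{Y^1_{1/2}}^2\lesssim\sum_NN\cdot N^{-2}\cY\lesssim\cY,\qquad
\|h\|_{Y^0_{1/2}}\lesssim1 .
\]
Lemma \ref{lem-Radon} now gives \eqref{upper}.
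\end{proof}

\section{Energy Estimates}\label{sec-energy}

\subsection{Weighted Linear Estimates}

\begin{lemma}\label{lem-lin}
Let $A(t,v)$ be a symmetric matrix, and consider on a bounded time interval the equation
\[
\pt_tw=\dv(A\nabla w-bw)+S,\qquad w|_{t=0}=0 .
\]
\begin{enumerate}
\item[(i)] Let $k\ge2$. Suppose that $A\gtrsim\inn v^{-1}\mathbb I$, that $A$ and $b$ are bounded
in $L^\infty_tX^k_{1/2}$, and that $S\in L^2_tX^{k-1}_{n+3/2}$. Then there is a unique solution in
$L^\infty_tX^2_n$, and it satisfies
\[
\|w\|_{L^\infty_tX^k_n}\lesssim\|S\|_{L^2_tX^{k-1}_{n+3/2}} .
\]
\item[(ii)] Suppose instead that $A\ge0$, that $\pt_kA_{ij}$ is symmetric in $i,j,k$, and that $A$
and $b$ are bounded in $L^\infty_tX^4_{1/2}$. Then every solution in $C^1_tX^5_n$ satisfies
\[
\frac{\mathrm d}{\mathrm dt}\|w\|_{X^3_n}^2\lesssim\|w\|_{X^3_n}^2+\|S\|_{X^3_n}^2 .
\]
\end{enumerate}
\end{lemma}

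\begin{proof}
Let $m_j=\inn v^{2(n+j)-3}$. We apply $\nabla^j$ to the equation and pair the result with
$m_j\nabla^jw$.

(i) Let $E=\|w\|^2_{X^k_n}$ and $D=\sum_{j\le k}\int m_jA\nabla\nabla^jw\cdot\nabla\nabla^jw$. By
the lower bound on $A$,
\[
\|w\|^2_{X^{k+1}_{n-3/2}}\lesssim D+E .
\]
Since $A$ is bounded, the part of the principal term in which a derivative falls on $m_j$ is
$O((DE)^{1/2})$. By \eqref{algebra}, $\|\dv(bw)\|_{X^{k-1}_{n+3/2}}\lesssim E^{1/2}$. After one
integration by parts when $j\ge1$, the term $S-\dv(bw)$ thus contributes at most
$C(\|S\|_{X^{k-1}_{n+3/2}}+E^{1/2})(D+E)^{1/2}$.

The commutator $C_j=[\nabla^j,A]\nabla w$ contributes at most
$C\|C_j\|_{X^0_{n+j+1/2}}(D+E)^{1/2}$. It consists of products $\nabla^pA\,\nabla^{j+1-p}w$ with
$1\le p\le j$. On a rescaled dyadic annulus we use $H^{k-p}\cdot H^{p-1/3}\subset L^2$, which holds
because $k-1/3>3/2$, together with $\|A(N\cdot)\|_{H^k}\lesssim N^{-1/2}$. This gives
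\[
N^{n+j+1/2}\|C_j(N\cdot)\|_{L^2}\lesssim N^{n-1}\|w(N\cdot)\|_{H^{k+2/3}}
\lesssim\big(N^n\|w(N\cdot)\|_{H^k}\big)^{1/3}\big(N^{n-3/2}\|w(N\cdot)\|_{H^{k+1}}\big)^{2/3}.
\]
Summing in $N$, the commutators contribute $O(E^{1/6}(D+E)^{5/6})$. By Young's inequality,
$E'+D\lesssim E+\|S\|^2_{X^{k-1}_{n+3/2}}$, and the estimate follows.

For existence, add $\eta\dv(\inn v^2\nabla w)$ to the equation. The resulting operator is bounded
and satisfies G{\aa}rding's inequality for the pair $X^{k+1}_n\subset X^k_n$, so Lions' theorem
gives a solution. The errors produced by the new term are absorbed by its own dissipation, so the
estimate is uniform as $\eta\to0$. Uniqueness follows from the case $j=0$ of the computation.

(ii) Now $j\le3$. We have
\[
\int m_j\,\dv(A\nabla\nabla^jw)\cdot\nabla^jw\le\frac12\int\dv(A\nabla m_j)\,|\nabla^jw|^2
\lesssim\|w\|_{X^3_n}^2 .
\]
The term with $b\cdot\nabla\nabla^jw$ is integrated by parts in the same way. The only other terms
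with $j+1$ derivatives of $w$ have the form
$\int m_j\sum_{i,k,l}\pt_kA_{il}\,\pt_i\pt_l\psi\,\pt_k\psi$, where $\psi$ is a derivative of $w$
of order $j-1$. By the symmetry in $k$ and $l$, such a term equals
\begin{equation}\label{trick}
\frac12\int m_j\sum_{i,k,l}\pt_kA_{il}\,\pt_i(\pt_l\psi\,\pt_k\psi),
\end{equation}
and one more integration by parts bounds it by $C\|w\|^2_{X^3_n}$. The remaining terms come from
at most two derivatives of $\nabla^2A\,\nabla w$ and at most three derivatives of $\nabla b\,w$.
They are controlled by \eqref{algebra}.
\end{proof}

\subsection{Pointwise Bound}

\begin{proposition}\label{prop-Linf}
Under the assumptions of Theorem \ref{theo-2}, $F(t,v)\le M_1\inn v^{-n}$ for $t<T$, where $M_1$
depends only on $F_0$, $K$, $M$ and $T$.
\end{proposition}

\begin{proof}
By \eqref{hyp}, $w=(F-1)_+$ is supported in the ball $B_M$, and it suffices to bound $w$. By Lemmas
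\ref{lem-J}(i) and \ref{lem-stab},
\[
\frac{h^2}g=\frac{(\im\chi)^2J(\chi)}{\pi^2\phi}\le\frac{L^2}{4\pi^2\phi}\lesssim1
\qquad\text{for }|u|\le M .
\]
The Cauchy-Schwarz inequality in $\om$ then gives the key bound
\begin{equation}\label{key}
|b(v)\cdot\xi|^2\le(A\xi\cdot\xi)\,\cR^*(h^2/g)\lesssim A(v)\xi\cdot\xi
\qquad\text{for }|v|\le M,\ \xi\in\R^3 .
\end{equation}
For $p\ge2$, let $I_p=\int w^p$ and $z=w^{p/2}$. By \eqref{FP},
\[
I_p'=-p(p-1)\int_{F>1}w^{p-2}\big(A\nabla w\cdot\nabla w-F\,b\cdot\nabla w\big).
\]
We use \eqref{key}, and the bound $w^{p-2}F^2\lesssim1+w^p$ on $\{F>1\}\subset B_M$, to get
\begin{equation}\label{Lp}
I_p'+\int A\nabla z\cdot\nabla z\le Cp^2(1+I_p),
\end{equation}
with $C$ independent of $p$. Taking $p=2$, we find $\|F(t)\|_{L^2}\lesssim1$ for $t<T$.

Let $\Lambda=1+\cR^*|\chi|$. By \eqref{Planch} and Sobolev's inequality,
$\|\Lambda\|_{L^6(B_M)}\lesssim1+\|F\|_{L^2}\lesssim1$. For $|u|\le M$ we have
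$g\gtrsim\inn\chi^{-2}$, so Lemma \ref{lem-ell} gives $A\gtrsim\Lambda^{-2}\mathbb I$ on $B_M$.
Hence
\[
\|z\|_{L^3}\lesssim\|\nabla z\|_{L^{3/2}}\le\|\Lambda\|_{L^6(B_M)}\|\Lambda^{-1}\nabla z\|_{L^2}
\lesssim\Big(\int A\nabla z\cdot\nabla z\Big)^{1/2}.
\]
Since $\|z\|_{L^2}\le\|z\|_{L^1}^{1/4}\|z\|_{L^3}^{3/4}$, it follows that
$I_p\le\eta\int A\nabla z\cdot\nabla z+C\eta^{-3}I_{p/2}^2$ for every $\eta>0$. With
$\eta=cp^{-2}$, \eqref{Lp} becomes
\[
I_p'+I_p\le Cp^8(1+I_{p/2}^2).
\]
We conclude by the iteration of Alikakos \cite{Alikakos}. The numbers
$\mu_j=\max\{1,\sup_{t<T}I_{2^j}\}$ satisfy $\mu_j\le\max\{C_0^{2^j},C2^{8j}\mu_{j-1}^2\}$, where
$C_0$ depends on $\|F_0\|_{L^\infty}$ and $M$. Thus $\mu_j^{2^{-j}}$ is bounded, and so is $w$.
\end{proof}

\begin{remark}\label{rem-box}
Consider a smooth solution of $\pt_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\cQ(F)$ on $\T^3\times\R^3$,
with any smooth field $E(t,x)$. Suppose that $F(t,x,\cdot)$ is admissible and satisfies
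\eqref{hyp} at every $(t,x)$. The transport terms do not contribute to
$\frac{\mathrm d}{\mathrm dt}\iint w^p$, so \eqref{Lp} holds after integration in $x$. Hence $F$ and
its spatial density are bounded in $L^p$ by $Ce^{Cpt}$, for every $2\le p<\infty$. Under
\eqref{hyp}, the density therefore cannot develop a power-law singularity. Implosions are known to
occur for the inhomogeneous Landau equation with very hard potentials \cite{BCG}.
\end{remark}

\subsection{Gradient Estimate with Degenerate Diffusion}

\begin{lemma}\label{lem-H1}
Let $\cO\subset\R^3$ be a smooth bounded domain and $\zeta\in C_c^\infty(\cO;[0,1])$. Let $f$ be a
smooth solution of $\pt_tf=\dv(a\nabla f-\beta f)$ in $\cO$, with smooth coefficients. Suppose
that $\pt_ka_{ij}$ is symmetric in $i,j,k$, and that for some $\nu>0$,
\[
|f|\lesssim1,\qquad a\ge\nu\Lambda^{-2}\mathbb I,\qquad 1\le\Lambda\in H^2(\cO),\qquad
\|\Lambda\|_{H^1(\cO)}\lesssim1 .
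\]
Then $y=\int\zeta^4|\nabla f|^2$ satisfies, with norms taken on $\cO$ and constants independent of
$\nu$,
\[
y'+c\nu y^2\lesssim\nu^{-1}\|\Lambda\|_{H^2}\big(\|a\|_{H^2}^2+\|\beta\|_{H^1}^2\big)
+\nu\|\Lambda\|_{H^2}^3+\|\beta\|_{H^2}\,y^{1/2}.
\]
\end{lemma}

\begin{proof}
Set
\[
D=\int\zeta^4\Lambda^{-2}|\nabla^2f|^2,\qquad Q=\int\zeta^4\Lambda^{-2}|\nabla f|^4 .
\]
With summation over repeated indices, the derivative $\pt_kf$ satisfies
\[
\pt_t\pt_kf=\dv(a\nabla\pt_kf)+\pt_ka_{ij}\,\pt_i\pt_jf+\pt_i\pt_ka_{ij}\,\pt_jf
-\beta\cdot\nabla\pt_kf-\pt_k\beta\cdot\nabla f-(\dv\beta)\pt_kf-f\,\pt_k\dv\beta .
\]
We multiply by $\zeta^4\pt_kf$ and integrate. The first term gives at most
$-\nu D+\frac12\int\dv(a\nabla\zeta^4)|\nabla f|^2$. In the second we write
$\pt_ka_{ij}\pt_i\pt_jf\,\pt_kf=\frac12\pt_ka_{ij}\,\pt_i(\pt_jf\,\pt_kf)$, as in \eqref{trick},
and integrate by parts. We also integrate the fourth term by parts. No second derivative of $f$
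remains outside $D$, and we obtain
\begin{align}
\tfrac12y'+\nu D
&\lesssim\int\zeta^2\big(|a|+|\nabla a|+|\nabla^2a|+|\beta|+|\nabla\beta|\big)|\nabla f|^2
+\|\beta\|_{H^2}\,y^{1/2}\notag\\
&\lesssim\|\Lambda\|_{L^\infty}\big(\|a\|_{H^2}+\|\beta\|_{H^1}\big)Q^{1/2}
+\|\beta\|_{H^2}\,y^{1/2}.\label{H1a}
\end{align}

Next we show that the degenerate dissipation controls $Q$. Since $f$ is bounded and
$\Lambda\ge1$,
\begin{align*}
Q=-\int f\,\dv\big(\zeta^4\Lambda^{-2}|\nabla f|^2\nabla f\big)
&\lesssim D^{1/2}Q^{1/2}+\int\zeta^3\Lambda^{-3/2}|\nabla f|^3\,(1+|\nabla\Lambda|)\\
&\lesssim D^{1/2}Q^{1/2}+Q^{3/4}\big(1+\|\nabla\Lambda\|_{L^4}\big).
\end{align*}
In three dimensions,
$\|\nabla\Lambda\|_{L^4}^4\lesssim\|\Lambda\|_{H^1}\|\Lambda\|_{H^2}^3$ and
$\|\Lambda\|_{L^\infty}^2\lesssim\|\Lambda\|_{H^1}\|\Lambda\|_{H^2}$. Therefore
$Q\lesssim D+\|\Lambda\|_{H^2}^3$. We use this to replace $\nu D$ by $c\nu Q$ in \eqref{H1a}, and
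absorb $Q^{1/2}$ by Young's inequality. Finally, $y^2\le\|\Lambda\|_{L^2}^2\,Q\lesssim Q$.
\end{proof}

\section{Proof of Theorem \ref{theo-1}}\label{sec-pf1}

\subsection*{STEP 1) Fixed point.}

Let $\eta$ be given by Proposition \ref{prop-smooth}(ii) for $F_0$, and let $\mathcal B$ be the
closed ball of radius $\eta$ in $L^\infty(0,T;X^2_n)$, where $T\le1$. For $f\in\mathcal B$, let
$A$ and $b$ be the coefficients of $F_0+f$. Let $w=\Phi(f)$ solve
\begin{equation}\label{iter}
\pt_tw=\dv(A\nabla w-bw)+\dv(A\nabla F_0-bF_0),\qquad w|_{t=0}=0 .
\end{equation}
By Proposition \ref{prop-smooth}, $A\gtrsim\inn v^{-1}\mathbb I$, and $A$, $b$ are bounded in
$X^3_{1/2}$. The source is then bounded in $X^2_{n+3/2}$. Lemma \ref{lem-lin}(i) with $k=3$ gives
$\|w\|_{L^\infty_tX^3_n}\lesssim\sqrt T$, so $\Phi$ maps $\mathcal B$ to itself for small $T$.

Let $\tilde f\in\mathcal B$ have coefficients $\tilde A$, $\tilde b$ and image $\tilde w$. Then
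$w-\tilde w$ solves the linear equation with coefficients $A$, $b$ and source
\[
S=\dv\big((A-\tilde A)\nabla(F_0+\tilde w)-(b-\tilde b)(F_0+\tilde w)\big).
\]
By Proposition \ref{prop-smooth} and \eqref{algebra},
$\|S\|_{X^1_{n+3/2}}\lesssim\|f-\tilde f\|_{X^2_n}$. Lemma \ref{lem-lin}(i) with $k=2$ shows that
$\Phi$ is a contraction for small $T$. Its fixed point gives a solution $F=F_0+f$. The time $T$
depends only on $K$, on $\kappa(F_0)$ and on finitely many seminorms of $F_0$.

\subsection*{STEP 2) Regularity and continuation.}

Suppose that, on a bounded interval $[0,T)$, a solution satisfies
\begin{equation}\label{cont}
\sup_{t<T}\|F(t)-F_0\|_{X^2_n}<\infty,\qquad \inf_{t<T}\kappa(F(t))>0 .
\end{equation}
If $F-F_0$ is bounded in $X^k_n$, then $A$ and $b$ are bounded in $X^{k+1}_{1/2}$. Lemma
\ref{lem-lin}(i), applied to \eqref{iter}, then bounds $F-F_0$ in $X^{k+1}_n$. By induction, $F$
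is bounded in $S^{-n}$ and $\pt_tF$ is bounded in every $X^k_{n+3/2}$. It follows that the
coefficients are continuous in time, and that $F-F_0\in C^1_tX^k_n$ for all $k$. Restarting Step 1
at times close to $T$, we see that \emph{\eqref{cont} implies that the solution extends beyond
$T$.}

\subsection*{STEP 3) Uniqueness, positivity and conservation laws.}

Let $F\in C([0,T];S^{-n})$ be any admissible solution. By Proposition \ref{prop-smooth}, applied
with $G=F(t)$, its margin is bounded below and $\pt_tF$ is bounded in $X^2_{n+3/2}$. Thus $F-F_0$
belongs to $\mathcal B$ for a short time and is the fixed point of Step 1. This proves uniqueness.
Since $A\ge0$ and $\dv b$ is bounded, the $L^2$ estimate for the negative part of $F$ gives
$F\ge0$. Finally, with $\pt_\om=\om\cdot\nabla$,
\[
\frac{\mathrm d}{\mathrm dt}\int F\psi\dd v
=-\int_\Sigma J(\chi)\big(\phi\,\cR(\pt_\om F\,\pt_\om\psi)-\phi'\,\cR(F\,\pt_\om\psi)\big).
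\]
For $\psi=1,v_i,|v|^2$, the function $\pt_\om\psi$ is constant on each plane $\om\cdot v=u$, and
the integrand vanishes. \qed

\section{Proof of Theorem \ref{theo-2}}\label{sec-pf2}

Assume \eqref{hyp}. In this section, constants depend only on $F_0$, $K$, $M$ and $T$.

\subsection*{STEP 1) Rescaled equations.}

By Proposition \ref{prop-Linf}, $F(t)$ satisfies \eqref{rough} uniformly for $t<T$. Fix $T'<T$ and
set
\[
y_N(t)=y_N[F(t)],\qquad \cY=\sup_{t\le T'}\cY[F(t)],
\]
in the notation of \eqref{defY}. The number $\cY$ is finite because $F\in C([0,T'];S^{-n})$. On
$\cO_N$, the function $F_N$ is bounded uniformly in $N$ and solves
\[
\pt_tF_N=\dv(a\nabla F_N-\beta F_N),\qquad a(t,x)=N^{-2}A(t,Nx),\quad\beta(t,x)=N^{-1}b(t,Nx).
\]
By \eqref{sym}, the gradient of $a$ is fully symmetric. By Proposition \ref{prop-rough},
$a\gtrsim N^{-3}\Lambda_N^{-2}\mathbb I$, and
\[
\|a\|_{H^2}\lesssim N^{-5/2}\cY^{1/2},\qquad \|\beta\|_{H^1}\lesssim N^{-3/2},\qquad
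\|\beta\|_{H^2}\lesssim N^{-3/2}\cY^{1/2},\qquad \|\Lambda_N\|_{H^2}\lesssim\cY^{1/2}.
\]
Lemma \ref{lem-H1} with $\nu\approx N^{-3}$ gives
\[
y_N'+cN^{-3}y_N^2\lesssim N^{-2}\cY^{3/2}+\cY^{1/2}+N^{-3}\cY^{3/2}+N^{-3/2}\cY .
\]
Since $N^{-3/2}\cY\le N^{-3}\cY^{3/2}+\cY^{1/2}$, we arrive at
\begin{equation}\label{ODE}
y_N'+cN^{-3}y_N^2\le CN^{-2}\cY^{3/2}+C\cY^{1/2}\qquad\text{on }[0,T'].
\end{equation}

\subsection*{STEP 2) Uniform gradient bound.}

We use \eqref{ODE} in two ways. Dropping the dissipation, and using $y_N(0)\lesssim1$, we get
\[
y_N\lesssim\cY^{1/2}+N^{-2}\cY^{3/2}.
\]
On the other hand, $y_N'\le C\cY^{1/2}$ whenever $y_N\ge C'N^{1/2}\cY^{3/4}$, with $C'$ large.
Hence
\[
y_N\lesssim\cY^{1/2}+N^{1/2}\cY^{3/4}.
\]
The first bound is the better one far out in the tail, and the second near the origin. Since
\[
\min\big\{N^{-2}\cY^{3/2},\,N^{1/2}\cY^{3/4}\big\}
\le\big(N^{-2}\cY^{3/2}\big)^{1/5}\big(N^{1/2}\cY^{3/4}\big)^{4/5}=\cY^{9/10},
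\]
taking the supremum over $N$ and $t\le T'$ gives $\cY\lesssim\cY^{9/10}$. Thus $\cY\lesssim1$,
uniformly in $T'<T$.

\subsection*{STEP 3) Higher regularity.}

By Proposition \ref{prop-rough} and the embedding $H^2\subset L^\infty$, the functions $\Lambda_N$
are now uniformly bounded. Therefore, on $[0,T)$,
\[
A\gtrsim\inn v^{-1}\mathbb I,\qquad \|A\|_{X^2_{1/2}}+\|b\|_{X^2_{1/2}}\lesssim1 .
\]
The function $w=F-F_0$ solves \eqref{iter}, whose source is bounded in $X^1_{n+3/2}$. Lemma
\ref{lem-lin}(i) with $k=2$ bounds $w$ in $X^2_n$. Thus \eqref{cont} holds, and Step 2 of Section
\ref{sec-pf1} gives the bounds on all derivatives and the inequality $T<T_*$. The converse
statement follows from the continuity of $F$ in $S^{-n}$ and Proposition \ref{prop-smooth}(ii).
\qed

\section{Proof of Theorem \ref{theo-3}}\label{sec-pf3}

Here constants are independent of $K$. We write $J_K$ for the function $J$ with cutoff $K$, and
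$\bar A[\cdot]$, $\bar b[\cdot]$ for the Landau coefficients, which are linear in the density.

\subsection*{STEP 1) Stable Landau solutions.}

By Proposition \ref{prop-smooth}(ii) and compactness of $[0,T]$, there is $\eta>0$ such that the
functions $F=f(t)+w$, with $t\le T$ and $\|w\|_{X^3_n}\le\eta$, have a uniformly positive margin.
Choose $K_0$ such that $|\chi[F]|\le K_0^2/2$ for all of them. For $K\ge K_0$ and
$|z|\le K_0^2/2$,
\[
J_K(z)=\log K+J_{K_0}(z)+r_K(z),\qquad
r_K(z)=\frac12\int_{K_0^2}^{K^2}\Big(\frac s{|s+z|^2}-\frac1s\Big)\dd s-\log K_0 ,
\]
and $r_K$ is bounded with all its derivatives, uniformly in $K$. Let $A$ and $b$ be the
coefficients of $F$ divided by $\log K$. By Proposition \ref{prop-smooth}(i) with cutoff $K_0$,
and by Lemma \ref{lem-Radon},
\begin{equation}\label{close}
\|A-\bar A[f]\|_{X^4_{1/2}}+\|b-\bar b[f]\|_{X^4_{1/2}}\lesssim\|w\|_{X^3_n}+\frac1{\log K}.
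\end{equation}
In particular, $A$ and $b$ are bounded in $X^4_{1/2}$.

Now let $w(t)=F^K(t/\log K)-f(t)$. By \eqref{Landau} and Lemma \ref{lem-Radon},
$f-f(0)\in C^1([0,T];X^k_n)$ for all $k$. The same regularity holds for $w$ as long as it is
defined, and
\[
\pt_tw=\dv(A\nabla w-bw)+S,\qquad S=\dv\big((A-\bar A[f])\nabla f-(b-\bar b[f])f\big),\qquad
w(0)=0 .
\]
While $\|w\|_{X^3_n}\le\eta$, \eqref{close} gives
$\|S\|_{X^3_n}\lesssim\|w\|_{X^3_n}+1/\log K$. Lemma \ref{lem-lin}(ii), which requires no
ellipticity, and Gr\"onwall's inequality then give $\|w\|_{X^3_n}\le C/\log K$. For large $K$ this
is less than $\eta/2$. By continuity and the criterion \eqref{cont}, the solution exists and
satisfies this bound for all $t\le T$. The first assertion follows from \eqref{algebra}.

\subsection*{STEP 2) Unstable Landau solutions.}

For admissible $F$, the function $\chi(\om,\cdot)$ is the boundary value of
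\[
\chi(\om,z)=-\int\frac{F(v)}{(z-\om\cdot v)^2}\dd v,\qquad \im z<0,
\]
which is holomorphic and tends to zero at infinity. Its boundary curve does not meet
$(-\infty,0)$. By the argument principle, $s+\chi(\om,z)$ has no zero with $\im z<0$, for any
$s>0$. Suppose that $F^K(t/\log K)\rightharpoonup f(t)$ along a sequence. Since mass and energy
are bounded, the corresponding holomorphic functions converge locally uniformly. By Hurwitz's
theorem, $s+\chi[f(t)](\om,\cdot)$ has no zero either. Thus $f(t)$ has no growing mode. \qed

\end{document}
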